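\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\leg}{\operatorname{leg}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1:} }

\title{Relative hyperbolicity of mapping tori of hyperbolic and relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the mapping torus of an injective endomorphism $\phi$ of an infinite hyperbolic group is relatively hyperbolic exactly when some conjugacy class grows exponentially under $\phi$, once the powers of Baumslag--Solitar elements are given length one. We also find its smallest peripheral structure. The group may have torsion and $\phi$ need not be onto. We prove the corresponding theorem for automorphisms of an arbitrary finitely generated relatively hyperbolic group that preserve the peripheral structure. As an application, an ascending HNN extension of a hyperbolic group is hyperbolic if and only if it has no Baumslag--Solitar subgroup.
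\end{abstract}

\section{Introduction}

Let $G$ be a finitely generated group and $\phi\colon G\to G$ an injective endomorphism. Its \emph{mapping torus} is
\[\Gamma=\langle G,t\mid tgt^{-1}=\phi(g),\ g\in G\rangle .\]
For automorphisms of free groups, growth decides the geometry of $\Gamma$. By Bestvina--Feighn \cite{BF} and Brinkmann \cite{Br}, $\Gamma$ is hyperbolic exactly when $\phi$ has no nontrivial periodic conjugacy class. Ghosh \cite{Gh} proved that $\Gamma$ is relatively hyperbolic (meaning strongly, and relative to proper subgroups) exactly when $\phi$ grows exponentially; necessity comes from work of Macura \cite{Mac}. The peripheral subgroups are also described by Gautero--Lustig \cite{GaL} and by Dahmani--Li \cite{DL}, who treat free products as well. Dahmani and Krishna \cite{DK} extended the theorem to automorphisms of torsion-free hyperbolic groups.

We extend it to all injective endomorphisms of all hyperbolic groups. The criterion has to change. Under $a\mapsto a^2$, $b\mapsto b^2$ every nontrivial conjugacy class of $F(a,b)$ grows exponentially, yet $\Gamma=BS(1,2)*_{\langle t\rangle}BS(1,2)$ is not relatively hyperbolic.

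Call $c\in G$ \emph{dilated} if it has infinite order and $\phi^k(c)$ is conjugate to $c^d$ for some $k\ge1$ and $|d|\ge2$. Fix a finite generating set $S$. For a finite set $C$ of dilated elements, let $\|g\|_C$ be the least length of a conjugate of $g$ in the generating set $S\cup\bigcup_{c\in C}\langle c\rangle$. An element $g$ of infinite order is \emph{slow} if, for some $C$, the sequence $\|\phi^n(g)\|_C$ is bounded by a polynomial. It is \emph{fast} if, for every $C$, this sequence grows at least exponentially. An automorphism of a hyperbolic group has no dilated elements, so in that case these are the usual notions.

\begin{theorem}\label{A}
Let $G$ be an infinite hyperbolic group and $\phi$ an injective endomorphism. Then $\Gamma$ is relatively hyperbolic if and only if some element of $G$ is fast. More precisely, $\Gamma$ is hyperbolic relative to a finite family $\cQ$, possibly empty or equal to $\{\Gamma\}$, with these properties.
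\begin{enumerate}
\item An element of $G$ of infinite order is slow if it is parabolic, and fast otherwise.
\item Each $Q\in\cQ$ is the mapping torus of an injective endomorphism of an infinite finitely generated subgroup of $G$, and contains some $BS(1,d)$ with $d\ge1$.
\item Each $Q\in\cQ$ is parabolic in every relatively hyperbolic structure on $\Gamma$, and is not itself relatively hyperbolic.
\end{enumerate}
\end{theorem}

For automorphisms we can let $G$ be relatively hyperbolic, with no condition on its peripheral subgroups. Here slow and fast refer to conjugacy length in the generating set $S\cup\bigcup_{P\in\cP}P$.

\begin{theorem}\label{B}
Let $G$ be infinite, finitely generated and hyperbolic relative to a finite family $\cP$ of infinite subgroups. Let $\phi$ be an automorphism permuting their conjugacy classes. Then $\Gamma$ is hyperbolic relative to a finite family $\cQ$ for which the members of $\cP$ are parabolic, and:
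\begin{enumerate}
\item An element of $G$ of infinite order is slow if it is parabolic, and fast otherwise.
\item Each $Q\in\cQ$ has the form $(Q\cap G)\rtimes\Z$, with $Q\cap G$ infinite and finitely generated.
\item Each $Q\in\cQ$ is parabolic in every structure on $\Gamma$ in which the members of $\cP$ are parabolic.
\end{enumerate}
In particular, $\Gamma$ has such a structure with proper peripheral subgroups if and only if some element of $G$ is fast.
\end{theorem}

One consequence (Corollary \ref{hyp}) is that the mapping torus of an injective endomorphism of a hyperbolic group is hyperbolic exactly when it contains no $BS(1,d)$.

For free groups that corollary is due to Mutanguha \cite{Mu}, following I.~Kapovich \cite{Ka}. Mutanguha has also proved a relative hyperbolicity theorem for endomorphisms of free groups \cite{Mu2}, so we claim no priority when $G$ is free. Swathi Krishna \cite{Kr} treats endomorphisms of free products under a strict type-preservation hypothesis, and Linton \cite{Lt} treats mapping tori of free groups of infinite rank. Torsion cannot be removed from \cite{DK} by passing to finite index, unless $G$ is virtually torsion-free. By \cite{KW}, the example announced in \cite{OA} implies that some hyperbolic groups are not.

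We do not prove the common generalization of the two theorems, to non-surjective endomorphisms of relatively hyperbolic groups. Our argument uses that one-ended hyperbolic groups are co-Hopfian, and this fails in the relative setting.

\head{Idea of proof}
We induct on splittings of $G$ over finite groups. An automorphism has an irreducible train track representative, as in \cite{BH,Ly}. If it expands, we collapse its Nielsen paths and prove flaring, in the spirit of \cite{BFH,Br,Gh,DL}. A non-surjective endomorphism has an injective representative; here we adapt Mutanguha's use of long natural edges and of pullbacks \cite{Mu}. If that representative expands, then either translates of its images have bounded overlap, which gives flaring, or the tree is tiled by periodic lines. The remaining cases are graphs of groups, which we glue as in \cite{Da,BW}. One-ended pieces are handled by the JSJ decomposition, as in \cite{DK}.

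\section{Preliminaries}

\head{Height}
Let $h\colon\Gamma\to\Z$ send $G$ to $0$ and $t$ to $1$. Its kernel is $K=\bigcup_n t^{-n}Gt^n$. An element is \emph{positive} if its height $h$ is positive. For $\Delta\le\Gamma$ we write $\Delta_0=\Delta\cap K$.

\head{Suspensions}
Let $V$ be a $G$-set with finitely many orbits, and let $f\colon V\to V$ be \emph{$\phi$-equivariant}: $f(gx)=\phi(g)f(x)$. The direct limit $V_\infty$ of $V\xrightarrow{f}V\xrightarrow{f}\cdots$ is a $\Gamma$-set, with $t$ acting by $f$. Every $\Gamma$-orbit contains a \emph{periodic} point $x\in V$, that is, one with $f^k(x)=gx$ for some $g\in G$ and $k\geq1$. Take $k$ minimal and put $u=g^{-1}t^k$. Then $uG_xu^{-1}\le G_x$, and the stabilizer of $x$ in $\Gamma$ is the mapping torus $\langle G_x,u\rangle$. We call it the \emph{suspension} of $G_x$. It is two-ended if $G_x$ is finite. If $f$ is an injective simplicial map of a tree, the direct limit is a tree.

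\head{Trees}
Fix an integer $n_0$. A \emph{$G$-tree} is a simplicial tree with a cocompact action without inversions, whose edge stabilizers have order at most $n_0$. A \emph{splitting} is a minimal $G$-tree other than a point. We say that $T$ \emph{dominates} $T'$ if subgroups elliptic in $T$ are elliptic in $T'$. If $G$ is not two-ended, a splitting is the union of its \emph{natural edges}, the segments joining consecutive branch points. Let $b(T)$ be the number of orbits of directions at branch points. Let $\xi(G)$ be the supremum of $b$ over all splittings, or $0$ if there are none.

\begin{lemma}\label{access}
Suppose $G$ is not two-ended.
\begin{enumerate}
\item $\xi(G)$ is finite.
\item A vertex stabilizer $B$ of a splitting is finitely generated, and $\xi(B)<\xi(G)$.
\item In a sequence of splittings, each dominating the next, the family of elliptic subgroups is eventually constant.
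\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $e(T)=\sum_e1/|G_e|-\sum_v1/|G_v|$, summing over orbits. Suppose an edge has endpoints in different orbits and the same stabilizer as one of them. Collapsing its orbit does not change $e(T)$. When no such edge remains, Linnell's theorem \cite{Li} bounds the number of edge orbits in terms of $G$ and $n_0$. So $e(T)$ is bounded. Share the term of each edge equally between its ends. A vertex of valence two then contributes $0$, and a branch point contributes at least $1/(6n_0)$ for each orbit of directions at it. Hence $b(T)\le6n_0e(T)$.

(2) Finite generation holds because edge stabilizers are finite. Given a splitting $T_B$ of $B$, blow up the corresponding vertices of $T$ into copies of $T_B$. Old edges are attached at branch points of the resulting splitting $\widehat T$, so
\begin{equation}\label{blow}
b(\widehat T)\ge b(T)+\max\{1,b(T_B)\}.
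\end{equation}
Since $b(T)\ge1$, the claim follows.

(3) Let $\xi(T)$ be the maximum of $b$ over the splittings dominated by $T$. Suppose $T$ dominates $T'$ but not conversely, and let $T''$ realize $\xi(T')$. Some vertex stabilizer of $T''$ is not elliptic in $T$. Blow up $T''$ using its minimal subtree in $T$. The result is dominated by $T$, so $\xi(T)>\xi(T')$ by \eqref{blow}.
\end{proof}

\head{Representatives}
A \emph{representative} of $\phi$ is a $\phi$-equivariant self-map $f$ of a $G$-tree that takes vertices to vertices and each edge linearly onto a geodesic, possibly a point. One exists whenever $\phi$ takes elliptic subgroups to elliptic subgroups. The transition matrix has as its $(i,j)$ entry the number of times $f(e_j)$ crosses the orbit of $e_i$. If this matrix is nonzero and irreducible, we call $f$ \emph{irreducible}. We then use the Perron--Frobenius metric, in which $f$ stretches every edge by the spectral radius $\lambda\ge1$. If $\lambda=1$, the matrix is a permutation matrix.

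Every representative has \emph{bounded cancellation}: there is $C_f$ such that
\[d(fz,[fx,fy])\le C_f\qquad\text{for }z\in[x,y].\]
Indeed, $\phi$ is injective and edge stabilizers are finite, so the preimage of the midpoint of an edge is finite. By cocompactness these preimages have uniformly bounded diameter. A midpoint separating $fz$ from $[fx,fy]$ has preimages on both sides of $z$, so it is boundedly close to $fz$.

\subsection{Relatively hyperbolic groups}

A \emph{circuit} in a graph is an embedded cycle. A graph is \emph{fine} if each edge lies in finitely many circuits of each length. Following Bowditch \cite{Bo}, a finitely generated group $\Delta$ is hyperbolic relative to $\cQ$ if it acts on a connected fine hyperbolic graph, with finitely many edge orbits and finite edge stabilizers, so that $\cQ$ represents the conjugacy classes of infinite vertex stabilizers. The graph may be a point. Subgroups fixing a vertex are \emph{parabolic}, and the other elements of infinite order are \emph{loxodromic}. We use the following standard facts.

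\begin{itemize}
\item[(R1)] Peripheral subgroups are finitely generated. Distinct vertices have finite common stabilizer. An infinite subgroup without loxodromic elements is parabolic, and hence so is its normalizer \cite{Bo,Os,Tu}.
\item[(R2)] A peripheral subgroup may be replaced by the peripheral subgroups of a structure on it \cite[Corollary 1.14]{DS}. The maximal two-ended subgroup containing a loxodromic element may be added to the structure \cite{Os2}.
\item[(R3)] A graph as in the definition stays fine when finitely many orbits of edges with finite stabilizers are added \cite[\S4]{Bo}.
\item[(R4)] In the relative Cayley graph, each vertex on one side of a geodesic triangle is at uniformly bounded distance, \emph{in the word metric of a finite generating set}, from a vertex on another side \cite[Theorem 3.26]{Os}.
\end{itemize}

\begin{lemma}\label{collapse}
Let $X$ be a hyperbolic graph with a family of disjoint, connected, uniformly quasi-isometrically embedded subgraphs. Suppose that, for each $R$, the intersection of one member with the $R$-neighbourhood of another has uniformly bounded diameter. Collapse each member to a point. The resulting graph is hyperbolic, and its circuits of length $n$ lift to circuits of $X$ of length bounded in terms of $n$.
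\end{lemma}

\begin{proof}
Coning off uniformly quasiconvex subgraphs preserves hyperbolicity \cite[\S2]{KR}. Lift a circuit by inserting geodesics of the collapsed subgraphs. This gives a polygon with at most $2n$ uniformly quasigeodesic sides. Each side lies in a bounded neighbourhood of the others, so it is covered by at most $2n$ sets of bounded diameter.
\end{proof}

\section{Exponential growth case}

\subsection{A combination theorem}

The next proposition is a version for fine graphs of the theorem of Mj--Reeves \cite{MR}. It makes no assumption on how $\phi$ distorts vertex stabilizers.

\begin{proposition}\label{comb}
Let $G$ act on a connected fine hyperbolic metric graph $Z$, with finitely many edge orbits and finite edge stabilizers. Let $V$ be its vertex set, and let $f\colon V\to V$ be an injective $\phi$-equivariant quasi-isometric embedding. Assume:
\begin{itemize}
\item[(D)] For every $R$ there is $n_R$ such that $0<d(x,y)\le R$ implies $d(f^nx,f^ny)>R$ for all $n\ge n_R$.
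\end{itemize}
Assume also one of the following:
\begin{itemize}
\item[(F1)] $\phi$ and $f$ are bijective, and there are $N\geq1$ and $L$ such that, for all $x,y$,
\[d(f^Nx,f^Ny)\le\tfrac18\bigl(d(x,y)+d(f^{2N}x,f^{2N}y)\bigr)+L.\]
\item[(F2)] $Z$ is a tree, $f$ extends to a map multiplying all distances by $\lambda>1$, and for some $m$ the subtrees $f^m(Z)\cap gf^m(Z)$, $g\in G\setminus\phi(G)$, have uniformly bounded diameter.
\end{itemize}
Then $\Gamma$ is hyperbolic relative to the stabilizers of points of $V_\infty$.
\end{proposition}

\begin{proof}
Form a graph $X$ from $\Gamma\times_GZ$ by adding \emph{vertical} edges from $[\gamma,x]$ to $[\gamma t^{-1},fx]$. It is a tree of spaces over the Bass--Serre tree $\mathcal S$ of $\Gamma$. Each vertex $\gamma G$ of $\mathcal S$ has a single outgoing arrow, to $\gamma t^{-1}G$. The fibres are uniformly properly embedded: a path of length $R$ can be pushed $R$ steps forward into one fibre, and $f^R$ is a quasi-isometric embedding.

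\emph{$X$ is hyperbolic.} A $\rho$-section over a geodesic of $\mathcal S$ is a choice of a vertex in each fibre such that, along each arrow, the $f$-image of one is within $\rho$ of the next. Given two sections over $[-n,n]$, let $w_j$ be their distance in the $j$th fibre. By the Bestvina--Feighn theorem \cite{BF}, proved for general trees of hyperbolic spaces in \cite{KS}, it suffices to find $n$ such that $\max\{w_{-n},w_n\}\ge2w_0$ whenever $w_0$ is large in terms of $\rho$. Up to errors bounded in terms of $\rho$ and $n$, sections follow $f$ along arrows.

Under (F1), $\mathcal S$ is a line and $n=N$ works. Under (F2), choose $n$ with $\lambda^{n-2m}\ge3$. All arrows of $[-n,n]$ point towards one vertex $a$, and by symmetry $a\ge0$. Then
\[w_a=\lambda^aw_0+O(1)=\lambda^{n-a}w_n+O(1).\]
If $n-a<m$, this gives $w_n\ge3w_0-O(1)$. If $n-a\ge m$, then over $a$ both sections are close to both $g_1f^m(Z)$ and $g_2f^m(Z)$. Here $g_1^{-1}g_2\notin\phi(G)$, because the two incoming arrows are different. So $w_a$, and with it $w_0$, is bounded.

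\emph{Collapsing the vertical edges.} The components of the vertical subgraph correspond to the points of $V_\infty$. As $f$ is injective, each is a tree that embeds in $\mathcal S$, and so embeds isometrically in $X$. Suppose two of them contain long geodesics with $R$-close endpoints. Their projections share a long directed segment. Over it the two trees are boundedly close in $X$, hence in each fibre, and (D) bounds its length. So Lemma \ref{collapse} applies, and the collapsed graph $Y$ is hyperbolic. Its vertex set is $V_\infty$. It has finitely many edge orbits and finite edge stabilizers.

\emph{$Y$ is fine.} The circuits of length $n$ through an edge $e$ lift to circuits of length at most some $n'$. Translate so that the vertex of $\mathcal S$ lying $n'$ steps ahead of $e$ is $G$. All edges of our circuits then lie over vertices at most $2n'$ steps behind $G$. The edges over those vertices form finitely many $G$-orbits, have finite stabilizers, and have their endpoints in $V\subset V_\infty$. By (R3) they form a fine graph, so there are finitely many such circuits.
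\end{proof}

For the rest of this section $G$ is not two-ended, and $T_0$ is a splitting that carries a representative of $\phi$.

\subsection{Train tracks for automorphisms}

Assume that $\phi$ is onto. The following is the argument of Bestvina--Handel \cite{BH}; see \cite{Ly} for general graphs of groups.

\begin{lemma}\label{tt}
Some splitting $T$ dominated by $T_0$ carries an irreducible representative $f$ whose iterates are injective on each edge. If $\lambda=1$, then $f$ is an injective simplicial map.
\end{lemma}

\begin{proof}
Consider all representatives on $G$-trees that are dominated by $T_0$ and have no global fixed point. Passing to the minimal subtree, or collapsing a proper invariant subforest of a splitting, does not increase the spectral radius $\rho$.

We can also erase an orbit of valence-two vertices whose edges $e_1,e_2$ lie in different orbits. Let $A$ be the transition matrix. Given $\epsilon>0$, choose a positive vector $w$ with $Aw\le(\rho+\epsilon)w$, and say $w_1\le w_2$. Follow $f$ by the map that collapses $e_2$ and stretches $e_1$ over $e_1\cup e_2$. The new matrix satisfies $A'w'\le(\rho+\epsilon)w'$, where $w'$ is $w$ with $w_2$ deleted. Letting $\epsilon\to0$, one of the two choices does not increase $\rho$.

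These moves lead to at most $\xi(G)$ edge orbits. Nonnegative integer matrices of bounded size have only finitely many spectral radii below a given bound, so there is a least spectral radius $\lambda$. Choose $(T,f)$ realizing it with the fewest edge orbits. Then $T$ is a splitting and $f$ is irreducible. If $\lambda=1$, counting orders around the cycle of edge orbits gives $\phi(G_e)=G_{f(e)}$. So $f$ is injective on edges, and hence injective.

Let $\lambda>1$, and suppose $f^k$ is not locally injective at a point $x$ inside an edge. Replacing $x$ by an iterate, assume that $f(x)$ is a vertex. Choose $a,b$ very close to $x$, one on each side, such that $f^k(a)=f^k(b)$ and some iterate of $a$ is a vertex. For $1\le j<k$, equivariantly identify $f^j[x,a]$ with $f^j[x,b]$. These identifications occur in small disjoint stars about vertices, so the quotient $T'$ is a tree. Since $f^k$ factors through $T'$ and collapses no segment, $T'$ is a $G$-tree without a fixed point.

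Add to the vertex set the translates of the forward orbits of $a$ and $b$. Then $f$ descends to a map $f'$ of $T'$ that sends each edge to an edge path $\lambda$ times as long, and $f'(a)=f'(b)$. Redefine $f'$ to be constant on the translates of $[a,b]$, and tighten. Every edge had an iterate crossing such a translate. So a high power $n$ of the new matrix multiplies the length of every edge by less than $\lambda^n$. This contradicts the minimality of $\lambda$.
\end{proof}

We will also use that
\begin{equation}\label{onto}
\phi(G_x)=G_{f(x)}\quad\text{for every periodic vertex }x.
\end{equation}
For finite $G_x$, count orders. For infinite $G_x$, apply Lemma \ref{access}(3) to the twists of $T$ by the powers of $\phi$. It shows that $\phi^{-1}(G_{f(x)})$ is elliptic, and this group contains $G_x$.

\subsection{Nielsen paths and flaring}

Keep $(T,f)$ as in Lemma \ref{tt}, with $\lambda>1$. A turn is \emph{illegal} if some iterate of $f$ identifies its two directions. A segment without illegal turns is \emph{legal}, and $f$ maps it to a legal segment. Let $\leg(x,y)$ be the number of maximal legal subsegments of $[x,y]$. Then $\leg(fx,fy)\le\leg(x,y)$. Define a pseudometric
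\[d_\infty(x,y)=\lim_n\lambda^{-n}d(f^nx,f^ny)\le d(x,y),\]
and put $\kappa=C_f/(\lambda-1)$. The cancellation constant of $f^n$ is at most $\kappa\lambda^n$, so
\begin{equation}\label{add}
d_\infty(x,z)+d_\infty(z,y)\le d_\infty(x,y)+2\kappa\qquad\text{for }z\in[x,y].
\end{equation}

A \emph{Nielsen path} will mean a segment $[x,y]$ with exactly one illegal turn, such that $d_\infty(x,y)=0$ and $f^nx\ne f^ny$ for all $n$. Its two legs have the same length, at most $\kappa$. The endpoints of any shorter subsegment centred at the turn are identified by some $f^n$. If $[x,y]$ is a Nielsen path then so is $[fx,fy]$, and $f$ takes the end directions of the first to those of the second.

\begin{lemma}\label{finite}
The set $\cN$ of Nielsen paths has finitely many $G$-orbits.
\end{lemma}

\begin{proof}
Let $r$ bound the number of $G_x$-orbits of directions at any point $x$. The map $f^n$ identifies a direction with at most $rn_0$ directions at the same point. For $x\ne y$, it identifies at most $r^2n_0^2$ pairs consisting of a direction at $x$ and a direction at $y$. To see this, write such a pair as $(g\delta,g'\delta')$, with $g\in G_x$, $g'\in G_y$ and $\delta,\delta'$ orbit representatives. Then $\phi^n(g'^{-1}g)$ has at most $n_0$ possible values, and $g'^{-1}g$ determines $(g,g')$ up to $G_x\cap G_y$. Identifications persist as $n$ grows, so these bounds hold for all $n$ together. In particular there are finitely many orbits of illegal turns.

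Fix an illegal turn $\tau$ at $v$. Let $W_\tau$ be the set of pairs $(x,y)$ such that $[v,x]$ and $[v,y]$ are legal, start in the two directions of $\tau$, and have the same image under some $f^n$. With the root $(v,v)$, this is a tree of depth at most $\kappa$. It branches only where $x$ or $y$ is a vertex, and there only finitely. So its closure in $T\times T$ is a finite tree. The Nielsen paths centred at $\tau$ correspond to the \emph{missing leaves}, the leaves of the closure that are not in $W_\tau$.
\end{proof}

Subdivide $T$ at the endpoints of all Nielsen paths. Let $V$ be the new vertex set, which is still $f$-invariant, and let $\ell_-$ and $\ell_+$ be the least and greatest edge lengths. A segment is \emph{split} if it is a concatenation of edges and Nielsen paths with legal turns at all junctions. Iterates of a split segment are split after tightening. The $d_\infty$-distance between its endpoints is the total length of its edge terms.

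\begin{lemma}\label{stable}
There is $N_0$ such that, if $p,q\in V$ and $\leg(f^{N_0}p,f^{N_0}q)=\leg(p,q)$, then $[p,q]$ is split.
\end{lemma}

\begin{proof}
Choose $n=N_0$ so that, for every $\tau$, each pair in $W_\tau$ not identified by $f^n$ lies on a terminal arc of length $\ell_-/3$ leading to a missing leaf. Write $[p,q]=\alpha_1\cdots\alpha_s$ with the $\alpha_j$ maximal legal, and let $v_j$ be the endpoint of $\alpha_j$.

Let $z_j$ be the projection of $f^nv_j$ to $[f^np,f^nq]$, and put $z_0=f^np$. Each nontrivial $[z_{j-1},z_j]$ lies in $f^n\alpha_j$ and so is legal. As $[f^np,f^nq]$ has $s-1$ illegal turns, these occur at $z_1,\dots,z_{s-1}$, in this order. Thus $f^n\alpha_j$ and $f^n\alpha_{j+1}$ share exactly $[z_j,f^nv_j]$, and then diverge at an illegal turn.

Let $x_j\in\alpha_j$ and $y_j\in\alpha_{j+1}$ be the preimages of $z_j$. Pairs just beyond $(x_j,y_j)$ lie in $W_\tau$, where $\tau$ is the turn at $v_j$, but are not identified by $f^n$. So they lie on a terminal arc. Since the $\alpha_j$ are edge paths, $\alpha_j\cup\alpha_{j+1}$ contains a Nielsen path $\sigma_j$ centred at $v_j$, with endpoints within $\ell_-/3$ of $x_j$ and $y_j$.

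On $\alpha_j$ the point $y_{j-1}$ precedes $x_j$. So $\sigma_{j-1}$ and $\sigma_j$ overlap in less than an edge, and hence have disjoint interiors. Therefore $[p,q]$ is split.
\end{proof}

For $x,y\in V$ write $x\sim y$ if $d_\infty(x,y)=0$. Let $Z$ be the graph obtained from $T$ by identifying equivalent vertices, with edges of length one. Then $d_\infty\le\ell_+d_Z$.

Choose $n_1$ so that $V'=f^{n_1}(V)$ and $\cN'=f^{n_1}(\cN)$ consist of periodic orbits. By \eqref{onto}, $f$ is a bijection of $V'$, and hence of $\cN'$. For $x\in V$, let $x'$ be the point of $V'$ with $f^{n_1}x'=f^{n_1}x$. Then $x\sim x'$, so $f$ induces a bijection of the vertex set of $Z$. This bijection and its inverse are Lipschitz, by equivariance and cocompactness.

\begin{lemma}\label{chains}
If $x\sim y$ in $V'$, then $[x,y]$ is a split concatenation of members of $\cN'$; call it a \emph{chain}. A chain meets a legal segment, or a chain of another class, in length at most $4\kappa$. The graph $Z$ is fine and hyperbolic.
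\end{lemma}

\begin{proof}
The integer $\leg(f^nx,f^ny)$ is eventually constant. By Lemma \ref{stable}, $[f^nx,f^ny]$ is split for large $n$. It has no edge terms, and for larger $n$ its terms lie in $\cN'$. Pull them back by the bijection $f^n$. The junctions of the resulting path are legal because their images are.

Illegal turns in a chain are at most $2\kappa$ apart, which bounds its overlap with a legal segment. An overlap of two chains longer than $4\kappa$ contains an illegal turn together with the Nielsen paths of both chains centred there. One of these two paths contains the other, so they are equal, and the classes agree.

Add to $T$ an edge joining the endpoints of each member of $\cN'$, and an edge from each $x\notin V'$ to $x'$. The result is quasi-isometric to $T$, and is fine by (R3). The components of the graph of new edges, on the vertex set $V$, are the $\sim$-classes. By the first two assertions they satisfy the hypotheses of Lemma \ref{collapse}. Collapsing them gives $Z$, which is therefore hyperbolic and fine.
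\end{proof}

\begin{lemma}\label{uniform}
For every $R$ there is $N(R)$ such that, if $x,y\in V$ and $d_Z(x,y)\le R$, then $[f^nx,f^ny]$ is split for all $n\ge N(R)$.
\end{lemma}

\begin{proof}
Take a geodesic of $Z$ from $x$ to $y$. For $n\ge n_1$ it gives a path in $T$ from $f^nx$ to $f^ny$, made of at most $R$ legal segments and at most $R+1$ chains of distinct classes. The total number $i$ of Nielsen paths in these chains does not depend on $n$. Hence $\leg(f^nx,f^ny)\le i+2R+1$.

By Lemma \ref{chains}, the number of edges lying in a chain and also in another piece is bounded in terms of $R$. Any other edge of a chain is crossed exactly once, and so lies in $[f^nx,f^ny]$. Hence $\leg(f^nx,f^ny)\ge i-C(R)$ for a constant $C(R)$.

So after time $n_1$ the non-increasing sequence $\leg(f^nx,f^ny)$ drops a bounded number of times. Within a bounded time it is constant for $N_0$ steps, and Lemma \ref{stable} applies.
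\end{proof}

\begin{proposition}\label{aut}
$\Gamma$ is hyperbolic relative to the stabilizers of the $\sim$-classes. Each of these acts on a connected fine graph with finitely many edge orbits and two-ended edge stabilizers, whose vertex stabilizers are suspensions of vertex stabilizers of $T$.
\end{proposition}

\begin{proof}
We check (D) and (F1) for $Z$. Put $D_n=d_Z(f^nx,f^ny)$. If $0<D_0\le R$, then at time $N(R)$ the segment is split and has an edge term. So $D_n\ge\lambda^{n-N(R)}\ell_-/\ell_+$ for $n\geq N(R)$, which gives (D).

Let $[p,q]$ be an edge path inside a split segment. It becomes split after removing a piece of length at most $2\kappa$ from each end. Therefore
\[\ell_-\,d_Z(p,q)\le d_\infty(p,q)+8\kappa .\]
Now let $x,y$ be arbitrary. Cut a geodesic of $Z$ between them into $k\le D_0/R+1$ pieces of length at most $R$. For $N\ge N(R)$, the segment $[f^Nx,f^Ny]$ is covered by $k$ split segments. So it is a concatenation of at most $k$ paths $[p,q]$ as above. By \eqref{add},
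\[\ell_-D_N\le d_\infty(f^Nx,f^Ny)+10\kappa k\le\lambda^{-N}\ell_+D_{2N}+10\kappa\Bigl(\frac{D_0}{R}+1\Bigr).\]
Choosing first $R$ and then $N$ large gives (F1). Proposition \ref{comb} now proves the first assertion.

The group $\Gamma$ acts on the graph with vertex set $V'$ and edge set $\cN'$, with $t$ acting by $f$. This graph is a subgraph of a fine graph. Its components are the classes, and its edge stabilizers are suspensions of finite groups. This proves the second assertion.
\end{proof}

\subsection{Non-surjective endomorphisms}

\begin{lemma}\label{imm}
Suppose $\phi$ is not onto and the infinite vertex stabilizers of $T_0$ are co-Hopfian. Then some splitting dominated by $T_0$ carries a representative that is either constant, or irreducible and injective.
\end{lemma}

\begin{proof}
Assume that $\phi(G)$ is not elliptic in any splitting dominated by $T_0$. Put $H_n=\phi^n(G)$. By induction, $H_n$ has a nontrivial minimal subtree $U_n\subset T_0$. Through $\phi^n$ it is a splitting $T_n$ of $G$, and $T_n$ dominates $T_{n+1}$. The subtree $U_{n+1}$ meets every $H_n$-orbit of edges of $U_n$; otherwise $\phi(G)$ would be elliptic in a collapse of $T_n$. Let $f_0$ be a representative on $T_0$, with Lipschitz constant $L$ and cancellation constant $C\ge1$ for the simplicial metric.

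\emph{Case 1: the lengths of the natural edges of the $U_n$ are unbounded.}
If $x$ is a branch point of $U_n$, then $f_0x$ is within $C$ of a branch point $\beta(x)$ of $U_n$. To see this, choose $g\in H_n$ with $\phi(g)$ hyperbolic. By minimality, each of three directions at $x$ contains an end of the axis of an $H_n$-conjugate of $g$. The map $f_0$ sends these to ends of $U_{n+1}$. By bounded cancellation the three image ends are distinct, and their median is within $C$ of $f_0x$.

Each $U_n$ has at most $\xi(G)$ orbits of natural edges. So there are $n$ and $D\ge C$ such that some natural edge of $U_n$ is longer than $(L+6)D$, and none has length in $(D,(L+6)D]$. Collapse the natural edges of length at most $D$, and use the images of the branch points as vertices. Branch points at distance at most $(L+6)D$ become equal. Hence $\beta$ induces a well-defined $\phi$-equivariant map on the vertices of the collapsed tree.

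If $y\in[x,z]$ are branch points, then $\beta(y)$ is within $3C$ of its projection to $[\beta(x),\beta(z)]$, and that projection is a branch point. So the induced map preserves betweenness. Subdivide inverted edges at their midpoints, sending each to the midpoint of the image of its edge. Then collapse a maximal proper invariant subforest. The resulting representative is nonconstant, hence irreducible. It collapses no edge and preserves betweenness, so it is injective.

\emph{Case 2: these lengths are bounded.}
We show that $\phi$ is onto, a contradiction. The graphs $U_n/H_n$ have bounded size, and the maps $U_{n+1}/H_{n+1}\to U_n/H_n$ are surjective. So for large $n$ these maps are isomorphisms. Stabilizers can only decrease along them. Thus for large $n$ the edge groups and the finite vertex groups are unchanged, and the infinite vertex groups stay infinite. By Lemma \ref{access}(3), we may also assume that $T_n$ and $T_{n+1}$ have the same elliptic subgroups.

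Put $T=T_n$ and $H=\phi(G)$, and let $T^1\subset T$ be the minimal subtree of $H$. Then $T^1/H\to T/G$ is an isomorphism. Let $x\in T^1$ be a vertex with $G_x$ infinite. The group $\phi^{-1}(H_x)$ is infinite and elliptic, so $H_x=\phi(G_y)$ for some vertex $y$. Hence $\phi$ induces a surjection, and so a permutation, of the finite set of orbits of vertices with infinite stabilizer.

Let $B$ be such a stabilizer. For some $k\ge n$, a composition $\psi$ of $\phi^k$ with an inner automorphism maps $B$ into itself. The group $\psi(B)$ lies in a vertex stabilizer $B_0$ of $T_0$. Now $B_0$ is elliptic in $T$ and meets $B$ in an infinite group, so $B_0\le B$. Then $\psi(B_0)\le\psi(B)\le B_0$, and the co-Hopf property gives $B=B_0=\psi(B)$.

It follows that $H_x=G_x$ for every vertex $x$ of $T^1$. Since $T^1/H=T/G$, every edge of $T$ at such a vertex lies in $T^1$. So $T^1=T$ and $H=G$.
\end{proof}

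\begin{proposition}\label{endo}
Let $f$ be an irreducible injective representative on a splitting $T$, with $\lambda>1$. Then one of the following holds.
\begin{enumerate}
\item $\Gamma$ is hyperbolic relative to suspensions of vertex stabilizers of $T$.
\item $\Gamma$ acts cocompactly on a tree with two-ended edge stabilizers, whose vertex stabilizers are suspensions of vertex stabilizers of $T$ or of two-ended groups.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $f$ multiplies distances by $\lambda$, so (D) holds. For $g\in G\setminus\phi(G)$ put $O_n(g)=f^n(T)\cap gf^n(T)$. These subtrees decrease as $n$ grows.

We claim that for some $m$ no $O_m(g)$ has a branch point. A branch point of $O_n(g)$ gives directions $\delta,\delta'$ at vertices of $T$ with $f^n\delta=gf^n\delta'$. Changing $g$ on both sides by elements of $\phi^n(G)$, we may take $(\delta,\delta')$ from a fixed finite list. Suppose one pair occurs for $n_1<\dots<n_s$, with elements $g_1,\dots,g_s$. All the elements $\phi^{n_s-n_i}(g_i)$ carry $f^{n_s}\delta'$ to $f^{n_s}\delta$. They are distinct, since $\phi^j(g_i)\in\phi^j(G)\setminus\phi^{j+1}(G)$. So $s\le n_0$, and the claim follows.

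The group $\phi^m(G)$ acts on $f^m(T)$ with finitely many edge orbits, and edge stabilizers in $G$ are finite. So the $O_m(g)$ that contain an edge fall into finitely many $G$-orbits, and each is cocompact under its stabilizer. Each is therefore a segment of uniformly bounded length, or belongs to a family $\cL_0$ consisting of finitely many orbits of axes of elements of $G$.

Suppose that for some $n$ no $O_n(g)$ contains the $f^n$-image of an edge. Then the $O_n(g)$ have uniformly bounded diameter. So (F2) holds, and Proposition \ref{comb} gives (1).

Otherwise there is an edge $e$ such that $f^n(e)$ lies in a line of $\cL_0$ for infinitely many $n$. By irreducibility, some map $F=g_0f^k$, with $g_0\in G$, sends $e$ to a segment containing $e$ in its interior. Then $\ell_e=\bigcup_jF^j(e)$ is a line. For some $r$, infinitely many of the nested segments $f^rF^j(e)$ lie in lines of $\cL_0$. Only finitely many of those lines pass through a given edge. So $\ell=f^r(\ell_e)$ belongs to $\cL_0$, and $f^k(\ell)$ is a translate of $\ell$.

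Let $\cL$ be the set of translates of the lines $f^j(\ell)$. It is an $f$-invariant family with finitely many orbits of axes, and it covers $T$ by irreducibility. Distinct axes share no ray, because edge stabilizers are finite. So distinct members of $\cL$ have uniformly bounded overlap. As $f$ is injective and expanding, they share no edge.

The bipartite graph joining each line of $\cL$ to the vertices of $T$ on it is thus a tree. It has finite edge stabilizers, and $f$ induces an injective simplicial map on it. The direct limit gives (2).
\end{proof}

\section{Polynomial growth case}

We work in one of two settings. In setting (a), $G$ is hyperbolic and $\cE=\emptyset$. In setting (b), that of Theorem \ref{B}, $\cE$ is the set of conjugates of members of $\cP$.

Let $\Delta\le\Gamma$ have $h(\Delta)\ne0$. An element $c\in\Delta_0$ of infinite order is \emph{$\Delta$-dilated} if $ucu^{-1}=c^d$ for some positive $u\in\Delta$ and some $|d|\ge2$. A sequence $(g_n)$ in $\Delta_0$ is \emph{tame} if $g_n$ is a product of polynomially many factors from a fixed finite union of sets of the following kinds:
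\begin{itemize}
\item single elements of $\Delta_0$;
\item cyclic groups generated by $\Delta$-dilated elements;
\item groups $P\cap\Delta$ with $P\in\cE$.
\end{itemize}
Tameness is preserved by termwise products and inverses, by conjugation by a fixed element of $\Delta$, and by enlarging $\Delta$. For positive $u,v\in\Delta$, write $u\approx v$ if $(u^{an}v^{-bn})$ is tame for some $a,b\ge1$ with $ah(u)=bh(v)$. This is an equivalence relation. We call $\Delta$ \emph{polynomial} if all its positive elements are equivalent.

\begin{lemma}\label{poly}
Fix a positive $u\in\Delta$. The following are equivalent:
\begin{enumerate}
\item $\Delta$ is polynomial;
\item $u\approx gug^{-1}$ for all $g\in\Delta_0$;
\item $(u^ngu^{-n})$ is tame for all $g\in\Delta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly (1) implies (2). By (2), $(u^{an}gu^{-an}g^{-1})$ is tame for some $a$. Multiplying by $g$ and conjugating by $u^r$, $0\le r<a$, gives (3). Assume (3) and let $v$ be positive. Write $v^b=gu^a$ with $g\in\Delta_0$. Then $v^{bn}u^{-an}=\prod_{j<n}u^{aj}gu^{-aj}$ is tame.
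\end{proof}

The next estimate is a form of the exponential divergence argument recalled in \cite[\S1.4]{DK}.

\begin{lemma}\label{log}
Let $\Delta\le\Gamma$ be finitely generated, with a relatively hyperbolic structure, and let $g\in\Delta_0$ be loxodromic. Let $\Sigma\subset\Delta_0$ be a finite union of single elements and parabolic subgroups. If $\gamma\in\Delta$ and $\gamma g\gamma^{-1}$ is a product of $\ell\ge2$ elements of $\Sigma$, then $|h(\gamma)|=O(\log\ell)$, with a constant independent of $\gamma$.
\end{lemma}

\begin{proof}
Work in the relative Cayley graph, with metric $\hat d$, and put $w=\gamma g\gamma^{-1}$. Each element of $\Sigma$ is spelled by a path of bounded length whose vertices have bounded height. So there is a path $p$ from $1$ to $w^m$ with $O(m\ell)$ edges and vertices of bounded height. The set $\gamma\langle g\rangle$ is a uniform quasi-axis of $w$, and $\hat d(1,w)=O(\ell)$. After multiplying $\gamma$ by a power of $g$, we therefore have $\hat d(1,\gamma)=O(\ell)$.

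Take $m=C_1\ell$ with $C_1$ a large constant. Let $z$ be a middle vertex of a geodesic from $\gamma$ to $\gamma g^m=w^m\gamma$. By (R4) and repeated bisection, a vertex on one side of a geodesic $N$-gon is at word distance $O(\log N)$ from a vertex on another side. For the polygon with corners $\gamma,\gamma g,\dots,\gamma g^m$, this gives $h(z)=h(\gamma)+O(\log\ell)$.

Now close up the geodesic using $[1,\gamma]$, $p$ and $[w^m,w^m\gamma]$. If $C_1$ is large, $z$ is too far from the first and last of these. So $z$ is at word distance $O(\log\ell)$ from $p$, and $h(z)=O(\log\ell)$.
\end{proof}

A relatively hyperbolic structure on $\Delta$ is \emph{admissible} if every infinite group $P\cap\Delta$, $P\in\cE$, is parabolic.

\begin{corollary}\label{par}
Let $\Delta$ be finitely generated, with an admissible structure. Every polynomial subgroup $Q\le\Delta$ is two-ended or parabolic.
\end{corollary}

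\begin{proof}
Dilated elements are parabolic, since a loxodromic element is not conjugate to a proper power of itself. By Lemmas \ref{poly} and \ref{log}, $Q_0$ contains no loxodromic element. If $Q_0$ is finite, then $Q$ is two-ended. Otherwise (R1) applies.
\end{proof}

Call a finitely generated $\Delta\le\Gamma$ with $h(\Delta)\ne0$ \emph{good} if it has an admissible structure whose peripheral subgroups $Q$ are polynomial. In setting (a) we also require:
\begin{itemize}
\item[(BS)] If $Q$ is not two-ended, then $ucu^{-1}=c^d$ for some $c\in Q_0$ of infinite order, some positive $u\in Q$ and some $d\ge1$.
\end{itemize}

\begin{lemma}\label{base}
Let $B\le G$ be finitely generated, and let $u$ be positive with $uBu^{-1}\le B$. Then $\Delta=\langle B,u\rangle$ is polynomial and good in each of these cases: $B$ is finite or two-ended; $B$ lies in a member of $\cE$; $B$ is centralized by a positive element of $\Delta$.
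\end{lemma}

\begin{proof}
Use Lemma \ref{poly}(3) and the structure $\{\Delta\}$. Only the two-ended case needs comment. For suitable $k$, the $k$th powers in $B$ generate an infinite cyclic group $\langle c\rangle$, and $ucu^{-1}=c^d$ for some $d\ne0$. So (BS) holds with $u^2$. If $|d|\ge2$, then $c$ is dilated and $B$ is a finite union of cosets of $\langle c\rangle$. If $|d|=1$, then $u^ngu^{-n}$ has word length $O(n)$ for $g\in B$.
\end{proof}

For trees, the construction in the next lemma is that of \cite{Da} and \cite[Theorem 1.4]{BW}.

\begin{lemma}\label{glue}
Let $\Delta\le\Gamma$ act on a connected fine graph $\Omega$ with finitely many edge orbits, polynomial edge stabilizers and good vertex stabilizers. Suppose each infinite $P\cap\Delta$, $P\in\cE$, fixes a vertex. Then $\Delta$ is good.
\end{lemma}

\begin{proof}
The group $\Delta$ is finitely generated. After subdividing, we may assume that there are no inversions. (If a new vertex appears, its stabilizer is the polynomial stabilizer of an inverted edge; we only need this when that group is two-ended, and so good.) By Corollary \ref{par}, each edge stabilizer $\Delta_e$ at a vertex $v$ is parabolic in $\Delta_v$ or is two-ended. By (R2), we can add two-ended peripheral subgroups to make all of them parabolic. Choose fine hyperbolic graphs $Y_v$ for these structures, equivariantly. The infinite group $\Delta_e$ fixes a unique vertex $y(e,v)$ of $Y_v$. Form $Y$ from the disjoint union of the $Y_v$ by identifying $y(e,v)$ with $y(e,v')$ for each edge $e=[v,v']$.

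Suppose two edges $e,e'$ at $v$ lie on a common circuit of $\Omega$. By fineness, a finite-index subgroup of $\Delta_e$ fixes $e'$, so $y(e,v)=y(e',v)$. Thus all the edges in a block of $\Omega$ (a maximal $2$-connected subgraph) give the same point of $Y$. The incidence graph of vertices and blocks is a tree. So each $Y_v$ embeds in $Y$, and each circuit of $Y$ lies in one $Y_v$. Hence $Y$ is fine and hyperbolic, and defines an admissible structure on $\Delta$.

Let $Q$ be the stabilizer of a point obtained by gluing. It acts on the connected subgraph of $\Omega$ whose edges give that point. The vertex stabilizers $Q_v$ of this action are peripheral in $\Delta_v$, hence polynomial. Adjacent ones share positive elements. So all positive elements of all the $Q_v$ are equivalent in $Q$. This set of elements is invariant under conjugation, so $Q$ is polynomial by Lemma \ref{poly}(2).

It remains to check (BS) in setting (a). If some $Q_v$ is not two-ended, $Q$ inherits it. Otherwise all the $Q_v$ are commensurable. Take a positive $u\in Q_v$. For $g\in Q_0$, the elements $u$ and $gug^{-1}$ have a common power. Comparing heights, $g$ commutes with a power of $u$. Finite subgroups of $K$ have bounded order, and infinite subgroups of $G$ contain elements of infinite order. So if $Q_0$ is infinite, we can take $g$ of infinite order.
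\end{proof}

\section{Proof of the main theorems}

\begin{proposition}\label{induct}
Let $T_0$ be a $G$-tree that carries a representative of $\phi$ and in which the groups $P\cap G$, $P\in\cE$, are elliptic. Assume:
\begin{enumerate}
\item either $\phi$ is onto, or $\cE=\emptyset$ and the infinite vertex stabilizers of $T_0$ are co-Hopfian;
\item $\langle B,u\rangle$ is good whenever $B$ is an infinite vertex stabilizer of $T_0$ and $u\in Gt^k$, $k\ge1$, conjugates $B$ into itself.
\end{enumerate}
Then $\Gamma$ is good.
\end{proposition}

\begin{proof}
We induct on $\xi(G)$. If $G$ is finite or two-ended, use Lemma \ref{base}. If $G$ is infinite and elliptic, use (2). Otherwise we may assume that $T_0$ is a splitting. Let $(T,f)$ be given by Lemma \ref{tt} or Lemma \ref{imm}.

The suspension of each periodic vertex stabilizer $B$ of $T$ is good. Indeed, $\xi(B)<\xi(G)$, and the hypotheses pass to the action of $B$ on its minimal subtree in $T_0$. For this, note that the infinite vertex stabilizers of that action are vertex stabilizers for $G$, because $T_0$ dominates $T$. Note also that if $\phi$ is onto, then so is the induced endomorphism of $B$, by \eqref{onto}. There are now four cases.

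If $f$ is constant, then $\Gamma$ is the suspension of a vertex stabilizer.

If $\lambda=1$, then $\Gamma$ acts on the direct limit tree with two-ended edge stabilizers, and Lemma \ref{glue} applies.

If $\lambda>1$ and $\phi$ is onto, then the peripheral subgroups in Proposition \ref{aut} are good by Lemma \ref{glue}. An infinite group $P\cap G$ fixes a vertex of $V'$, so it lies in the stabilizer of that vertex's class and meets the other class stabilizers in finite groups. Hence $\Gamma$ is good by (R2).

If $\lambda>1$ and $\phi$ is not onto, apply Proposition \ref{endo}. In its first case use (R2). In its second case use Lemmas \ref{base} and \ref{glue}.
\end{proof}

In particular, $\Gamma$ is good when $G$ is virtually free and $\cE=\emptyset$, since then $T_0$ can be chosen with finite vertex stabilizers.

\begin{proposition}\label{oneend}
Suppose $\phi$ is an automorphism and $G$ is infinite and does not split over a finite group relative to $\cE$. Then $\Gamma$ is good.
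\end{proposition}

\begin{proof}
If $G$ is parabolic, use Lemma \ref{base}.

Suppose $G$ is virtually a closed surface group and $\cE=\emptyset$. Choose a characteristic closed orientable surface subgroup $J$ of finite index, and apply the Nielsen--Thurston classification to $\phi|_J$.
\begin{itemize}
\item If it is pseudo-Anosov, then $\Gamma$ is hyperbolic by Thurston's theorem \cite{Ot}.
\item If it has finite order, then some positive $u$ centralizes $J$. The centralizer of $J$ in $G$ is finite, so a power of $u$ centralizes $G$, and Lemma \ref{base} applies.
\item Otherwise its canonical reduction system is nonempty and is preserved by $\Gamma$. The dual tree has two-ended edge stabilizers and virtually free vertex stabilizers in $G$, so Lemma \ref{glue} applies.
\end{itemize}

In the remaining case we use the canonical JSJ tree of Guirardel--Levitt \cite[\S3.3 and \S4.1]{GL}. It is relative to $\cP$ and invariant under automorphisms preserving $\cP$, so $\Gamma$ acts on it. Its edge stabilizers in $G$ are finitely generated, and two-ended or parabolic. A vertex stabilizer $J\le G$ is of one of three kinds:
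\begin{itemize}
\item two-ended or parabolic;
\item rigid, in which case the induced outer automorphism of $J$ has finite order;
\item finite-by-(orbifold with boundary), with every infinite $P\cap J$ contained in a boundary subgroup.
\end{itemize}
By Lemma \ref{base}, the suspensions of edge stabilizers and of vertex stabilizers of the first two kinds are polynomial and good.

A group $J$ of the third kind is virtually free, so its suspension is good for $\cE=\emptyset$. The boundary subgroups that contain an infinite $P\cap J$ form finitely many conjugacy classes, which the suspension permutes. So each of them is normalized by a positive element, and is parabolic by Lemma \ref{base} and Corollary \ref{par}. The structure is therefore admissible for $\cE$, and Lemma \ref{glue} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Let $T_0$ be a Stallings--Dunwoody tree for $G$ relative to $\cE$ (\cite{Du}; see \cite[\S2.5 and \S3]{GL} for the relative case), and let $n_0$ bound the orders of its edge stabilizers. Its infinite vertex stabilizers are hyperbolic relative to the members of $\cE$ that they contain, and are one-ended relative to them. So $T_0$ carries a representative of $\phi$.

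In setting (a) these stabilizers are co-Hopfian: every one-ended hyperbolic group is, by Sela \cite{Se} in the torsion-free case and Moioli \cite{Mo} in general. In setting (b), $\phi^{-1}$ also preserves ellipticity. In both settings, an element $u$ as in Proposition \ref{induct}(2) therefore induces an automorphism of $B$. By Propositions \ref{oneend} and \ref{induct}, $\Gamma$ is good. Discard the two-ended peripheral subgroups, using (R2), and let $\cQ$ be the family that remains.

\emph{Item (3).} Apply Corollary \ref{par} with $\Delta=\Gamma$ and, in setting (a), also with $\Delta=Q$.

\emph{Item (1).} A loxodromic $g\in G$ is fast by Lemma \ref{log}, since each $G$-conjugate of $\phi^n(g)$ has the form $\gamma g\gamma^{-1}$ with $h(\gamma)=n$.

Let $g$ be parabolic. It lies in a polynomial subgroup with a positive element $u$, of height $k$ say, and $(u^ngu^{-n})$ is tame. Conjugate by a high power of $t$, which replaces $g$ by an iterate. We may then assume that $u\in Gt^k$, that all the factors lie in $G$, and that the dilated generators are dilated in the sense of the introduction. Now $u^ngu^{-n}$ is conjugate in $G$ to $\phi^{kn}(g)$. So $\|\phi^{kn}(g)\|_C$ is polynomially bounded for some $C$. Applying $\phi^r$ for $0\le r<k$, and adding the sets $\phi^r(C)$ to $C$, shows that $g$ is slow.

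In setting (b) the set $C$ is not needed. A dilated element of an automorphism has roots of unbounded order, so it is already parabolic in $G$.

\emph{Item (2).} Let $u\in Q$ have least positive height, and write $Q=\langle u,g_1,\dots,g_r\rangle$ with $g_i\in Q_0$. Put $A'=\langle u^ng_iu^{-n}:n\ge0,\ 1\le i\le r\rangle$, so that $Q_0=\bigcup_nu^{-n}A'u^n$. Each $P\cap Q$ is finite or equal to $P$. By tameness, $A'$ therefore lies in a finitely generated subgroup $A''\le Q_0$. Then $u^mA''u^{-m}\le A'$ for some $m\geq1$. The group
\[A=\langle u^jA''u^{-j}:0\le j<m\rangle\]
is finitely generated, satisfies $uAu^{-1}\le A$, and is conjugate into $G$. So $Q$ is the mapping torus of conjugation by $u$ on $A$. In setting (a), the elements $c,u$ given by (BS) generate a copy of $BS(1,d)$.

In setting (b), item (3) shows that $\phi^{-1}$ gives the same family $\cQ$. So the backward orbits of the $g_i$ also lie in a finitely generated subgroup of $Q_0$, and $Q_0=Q\cap G$ is finitely generated.

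\emph{The criterion.} If some element is fast, it is not parabolic, so the members of $\cQ$ are proper. If none is, then $K$ has no loxodromic element. By (R1), $\cQ=\{\Gamma\}$, and by item (3) there is no admissible structure with proper peripheral subgroups.
\end{proof}

\section{Applications}

\subsection{Hyperbolic ascending HNN extensions}

\begin{corollary}\label{hyp}
For an injective endomorphism $\phi$ of a hyperbolic group $G$, the following are equivalent.
\begin{enumerate}
\item $\Gamma$ is hyperbolic.
\item $\Gamma$ contains no $BS(1,d)$ with $d\ge1$.
\item There are no $k,d\ge1$ and $g\in G$ of infinite order with $\phi^k(g)$ conjugate to $g^d$.
\end{enumerate}
\end{corollary}

\begin{proof}
We may assume that $G$ is infinite. Hyperbolic groups have no Baumslag--Solitar subgroups, so (1) implies (2). An element $g$ as in (3) generates a copy of $BS(1,d)$ together with an element of $Gt^k$, so (2) implies (3). If $\cQ$ is nonempty, conjugating the pair in (BS) by a high power of $t$ contradicts (3). So (3) implies that $\cQ$ is empty and $\Gamma$ is hyperbolic.
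\end{proof}

\subsection{Growth of automorphisms}

For torsion-free hyperbolic groups the following dichotomy is in \cite{DK}.

\begin{corollary}
Let $G$, $\cP$ and $\phi$ be as in Theorem \ref{B}; for instance, let $\phi$ be any automorphism of an infinite hyperbolic group, with $\cP=\emptyset$. The relative conjugacy length of an element of infinite order grows either at most polynomially under both $\phi$ and $\phi^{-1}$, or at least exponentially under both. The elements of the first kind are those conjugate into one of finitely many finitely generated subgroups, which form an almost malnormal family in $G$.
\end{corollary}

\begin{proof}
The family $\cQ$ is the same for $\phi$ and $\phi^{-1}$, so item (1) gives the dichotomy. Each $Q\in\cQ$ has nonzero height, so its $\Gamma$-conjugates form finitely many $G$-conjugacy classes. Intersect representatives with $G$, and use item (2) and (R1).
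\end{proof}

\begin{thebibliography}{99}\footnotesize
\bibitem{BF} M.~Bestvina and M.~Feighn, A combination theorem for negatively curved groups, \emph{J. Differential Geom.} 35 (1992); addendum, 43 (1996).
\bibitem{BFH} M.~Bestvina, M.~Feighn and M.~Handel, Laminations, trees, and irreducible automorphisms of free groups, \emph{Geom. Funct. Anal.} 7 (1997).
\bibitem{BH} M.~Bestvina and M.~Handel, Train tracks and automorphisms of free groups, \emph{Ann. of Math.} 135 (1992).
\bibitem{BW} H.~Bigdely and D.~Wise, Quasiconvexity and relatively hyperbolic groups that split, \emph{Michigan Math. J.} 62 (2013).
\bibitem{Bo} B.~Bowditch, Relatively hyperbolic groups, \emph{Internat. J. Algebra Comput.} 22 (2012).
\bibitem{Br} P.~Brinkmann, Hyperbolic automorphisms of free groups, \emph{Geom. Funct. Anal.} 10 (2000).
\bibitem{Da} F.~Dahmani, Combination of convergence groups, \emph{Geom. Topol.} 7 (2003).
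\bibitem{DK} F.~Dahmani and S.~Krishna M~S, Relative hyperbolicity of hyperbolic-by-cyclic groups, \emph{Groups Geom. Dyn.} 17 (2023); arXiv:2006.07288.
\bibitem{DL} F.~Dahmani and R.~Li, Relative hyperbolicity for automorphisms of free products and free groups, \emph{J. Topol. Anal.} 14 (2022).
\bibitem{DS} C.~Dru\c tu and M.~Sapir, Tree-graded spaces and asymptotic cones of groups, \emph{Topology} 44 (2005).
\bibitem{Du} M.~Dunwoody, The accessibility of finitely presented groups, \emph{Invent. Math.} 81 (1985).
\bibitem{GaL} F.~Gautero and M.~Lustig, The mapping-torus of a free group automorphism is hyperbolic relative to the canonical subgroups of polynomial growth, arXiv:0707.0822.
\bibitem{Gh} P.~Ghosh, Relative hyperbolicity of free-by-cyclic extensions, \emph{Compos. Math.} 159 (2023).
\bibitem{GL} V.~Guirardel and G.~Levitt, Splittings and automorphisms of relatively hyperbolic groups, \emph{Groups Geom. Dyn.} 9 (2015); arXiv:1212.1434.
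\bibitem{Ka} I.~Kapovich, Mapping tori of endomorphisms of free groups, \emph{Comm. Algebra} 28 (2000).
\bibitem{KR} I.~Kapovich and K.~Rafi, On hyperbolicity of free splitting and free factor complexes, \emph{Groups Geom. Dyn.} 8 (2014).
\bibitem{KW} I.~Kapovich and D.~Wise, The equivalence of some residual properties of word-hyperbolic groups, \emph{J. Algebra} 223 (2000).
\bibitem{KS} M.~Kapovich and P.~Sardar, \emph{Trees of hyperbolic spaces}, Amer. Math. Soc., 2024; arXiv:2202.09526.
\bibitem{Kr} Swathi Krishna, Relative hyperbolicity of ascending HNN extension of groups, arXiv:2412.08140.
\bibitem{Li} P.~Linnell, On accessibility of groups, \emph{J. Pure Appl. Algebra} 30 (1983).
\bibitem{Lt} M.~Linton, The geometry of subgroups of mapping tori of free groups, arXiv:2510.03145.
\bibitem{Ly} R.~A.~Lyman, Train track maps on graphs of groups, \emph{Groups Geom. Dyn.} 16 (2022).
\bibitem{Mac} N.~Macura, Detour functions and quasi-isometries, \emph{Q. J. Math.} 53 (2002).
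\bibitem{MR} M.~Mj and L.~Reeves, A combination theorem for strong relative hyperbolicity, \emph{Geom. Topol.} 12 (2008).
\bibitem{Mo} C.~Moioli, \emph{Graphes de groupes et groupes co-hopfiens}, Ph.D. thesis, Universit\'e de Toulouse, 2013.
\bibitem{Mu} J.~P.~Mutanguha, The dynamics and geometry of free group endomorphisms, \emph{Adv. Math.} 384 (2021); arXiv:2005.11896.
\bibitem{Mu2} J.~P.~Mutanguha, work on relative hyperbolicity and Dehn functions of ascending HNN extensions of free groups, as reported in \cite{Kr} and \cite{Lt}.
\bibitem{OA} OpenAI, A torsion-free hyperbolic group that is not residually finite, preprint, 2026.
\bibitem{Os} D.~Osin, Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems, \emph{Mem. Amer. Math. Soc.} 179 (2006).
\bibitem{Os2} D.~Osin, Elementary subgroups of relatively hyperbolic groups and bounded generation, \emph{Internat. J. Algebra Comput.} 16 (2006).
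\bibitem{Ot} J.-P.~Otal, Le th\'eor\`eme d'hyperbolisation pour les vari\'et\'es fibr\'ees de dimension 3, \emph{Ast\'erisque} 235 (1996).
\bibitem{Se} Z.~Sela, Structure and rigidity in (Gromov) hyperbolic groups and discrete groups in rank 1 Lie groups II, \emph{Geom. Funct. Anal.} 7 (1997).
\bibitem{Tu} P.~Tukia, Conical limit points and uniform convergence groups, \emph{J. Reine Angew. Math.} 501 (1998).
\end{thebibliography}

\end{document}
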